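\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\title{A central limit theorem for longest cycles\\ in sparse random digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sD}{\mathsf{D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\begin{document}
\maketitle

\begin{abstract}
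Krivelevich, Lubetzky and Sudakov found the order, for large $c$, of the number of vertices missed by a longest cycle in the random digraph $\cD(n,c/n)$. Anastos and Frieze then showed that the length $L$ of this cycle, divided by $n$, converges when $c$ is sufficiently large. We determine the limit law of $L$ in the whole supercritical range: for every fixed $c>1$, the variable $(L-f(c)n)/\sqrt n$ converges to a nondegenerate centered normal law. Here $f(c)$ is the minimum of an explicit functional on sequences, and the variance is an explicit series in the unique minimizer. Both are real-analytic in $c$.
\end{abstract}

\section{Introduction}
This paper concerns the length $L(D)$ of a longest directed cycle in a sparse random digraph $D$. In the model $\cD(n,p)$ the vertex set is $[n]$, and each ordered pair of distinct vertices is an arc with probability $p$, independently of all others. Its undirected counterpart is $\cG(n,p)$. We take $p=c/n$ with $c>1$ fixed, and write w.h.p.\ for ``with probability tending to $1$ as $n\to\infty$''.

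For $\cG(n,c/n)$, paths of linear length were found by Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} and, for larger $c$, by Fernandez de la Vega~\cite{Fd}. Frieze~\cite{Frieze} showed that a longest cycle misses about $ce^{-c}n$ vertices when $c$ is large. Convergence of its length divided by $n$ was proved by Anastos and Frieze~\cite{AF1} for large $c$, by Anastos~\cite{Ana} for $c\ge20$, and recently by Bai, Wu and Yan~\cite{BWY} for all $c$. Anastos, Erde, Kang and Pfenninger~\cite{AEKP} proved a central limit theorem for $c\ge20$. As in the central limit theorem of Glasgow, Kwan, Sah and Sawhney~\cite{GKSS} for the matching number, the centering there is the mean, which is not identified to the accuracy of the fluctuations.

Less is known for digraphs. Krivelevich, Lubetzky and Sudakov~\cite{KLS} proved that w.h.p.\ a longest cycle of $\cD(n,c/n)$ misses at most $(2+\epsilon(c))e^{-c}n$ vertices, where $\epsilon(c)\to0$ as $c\to\infty$. They asked for accurate estimates for smaller $c$, down to the threshold. Anastos and Frieze~\cite{AF2} proved that $L/n$ converges when $c$ is sufficiently large. We know of no earlier limit law for the fluctuations of $L$, for any fixed $c>1$.

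We obtain such a law for every $c>1$, with explicit centering and variance. Let $\phi(s)=1-e^{-s}$, let $\rho\in(0,1)$ solve $\rho=\phi(c\rho)$, and for $p,x\ge0$ put
\[
\Psi(p,x)=\sup_{t\ge0}\big(p\phi(t)-xt\big)=
\begin{cases}p-x-x\log(p/x)&x<p,\\ 0&x\ge p.\end{cases}
\]
Define
\[
J(x)=\sum_{k\in\Z}\Psi\big(\phi(cx_{k-1}),x_k\big),\qquad f(c)=\inf_x J(x),
\]
where $x$ ranges over nonnegative sequences that tend to $\rho$ as $k\to-\infty$ and to $0$ as $k\to\infty$. We will show that there is a minimizer $x^*$, unique up to shifts of the index. Set $P^*_k=\phi(cx^*_{k-1})$, $y^*_k=\frac1c\log(P^*_k/x^*_k)$, $Q^*_k=\phi(cy^*_k)$ and
\begin{equation}\label{eq-sigma}
\sigma^2(c)=\sum_{k,l\in\Z}\big(P^*_{k\vee l}Q^*_{k\wedge l}-c\,x^*_{k\vee l}y^*_{k\wedge l}\big)-\Big(\sum_{k\in\Z}P^*_kQ^*_k\Big)^2 .
\end{equation}

\begin{maintheorem}\label{thm-1}
For every fixed $c>1$ and $D\sim\cD(n,c/n)$,
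\[
\frac{L(D)-f(c)\,n}{\sqrt n}\ \longrightarrow\ \mathcal N\big(0,\sigma^2(c)\big)\qquad\text{in distribution.}
\]
The same holds for the length of a longest directed path. The functions $f$ and $\sigma^2$ are positive and real-analytic on $(1,\infty)$.
\end{maintheorem}

The proof has three components, which we now outline.

The first replaces $L$ by the value of a linear program, in which one packs disjoint cycles and paths and pays a penalty for each path. An undirected penalized problem of this kind is used in~\cite{BWY}. We work with the dual program, whose variables are integer potentials on the vertices. Sprinkling is too expensive at the scale $\sqrt n$. Instead we observe that two kinds of randomness survive after conditioning on the least optimal potential. One shows that an optimal packing has few components, and the other lets us patch them together in the manner of Karp~\cite{Karp} (Theorem~\ref{thm-patch}).

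The second is deterministic. The distribution of the potentials is described by a front, that is, a minimizer of $J$. The existence of fronts is in the spirit of Aubry--Mather theory~\cite{Bangert}. The difficulty is uniqueness, since competing fronts would suggest a minimum of several Gaussians as the limit. We count the stable real fronts together with a class of complex ones, chosen as in a Lee--Yang argument~\cite{LY}. This count does not depend on $c$, and it equals $1$ when $c$ is large (Theorem~\ref{thm-front}).

The third is an interpolation in the style of Guerra~\cite{Guerra} and Franz and Leone~\cite{FL}. Arcs are gradually replaced by independent constraints on single vertices, until the value becomes a sum of independent variables. We control the error by cavity equations, related to those for matchings in~\cite{BLS}, and by a form of the pinning technique of~\cite{Mon,CKPZ}. The total error is $o(\sqrt n)$ (Theorem~\ref{thm-clt}).

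Section~\ref{sec:proof} contains the proofs, and Section~\ref{sec:concl} some remarks.

\section{Proof of main result}\label{sec:proof}

\subsection{Relaxing and patching}
Let $K=2\lceil\log^4n\rceil$. We write $A\lesssim B$, or $B\gtrsim A$, if $A\le K^{O(1)}B$, and $O^*(B)$ for a quantity whose absolute value is $\lesssim B$. The letters $\gamma$ and $M$ denote small and large positive constants depending on $c$, which may change from line to line. Let $\cP(n,c)$ be the multidigraph on $[n]$ with an independent Poisson$(c/n)$ number of arcs for each ordered pair, loops included.

A \emph{pinned digraph} is a multidigraph with a collection of \emph{lower pins} and \emph{upper pins}, each consisting of a vertex and an integer level. Every vertex carries a lower pin of level $-K$ and an upper pin of level $K$, called its \emph{walls}. Other pins have levels in $[-K,K]$ unless stated otherwise. A \emph{potential} $p=(a_v,b_v)_v$ is a real vector with
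\[
b_u\le a_v\ \text{ for each arc }u\to v,\qquad a_v\ge i\ \text{ for each lower pin }(v,i),\qquad b_u\le j\ \text{ for each upper pin }(u,j).
\]
Its cost is $H(p)=\sum_v(1+a_v-b_v)_+$, and the \emph{value} $C$ is the least cost of a potential.

Let $C_0(D)$ be the value of $D$ with walls only. This linear program is dual to a network flow problem, so
\begin{equation}\label{eq-dual}
C_0(D)=\max_{\cF}\big(|V(\cF)|-2K\nu(\cF)\big),
\end{equation}
where $\cF$ is a family of vertex-disjoint directed cycles and paths, and $\nu(\cF)$ is its number of paths. Given an optimal potential, complementary slackness says that $\cF$ is optimal exactly when the following hold. Its arcs are \emph{tight}, meaning $b_u=a_v$. It covers all vertices with $b_v<a_v+1$ and none with $b_v>a_v+1$. Its paths start at $a=-K$ and end at $b=K$.

The next three theorems are proved in Sections~\ref{sec:patch}, \ref{sec:front} and~\ref{sec:clt}.

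\begin{theorem}\label{thm-patch}
Let $D\sim\cP(n,c')$ with $c'=c+o(1)$, and suppose that $C_0(D)/n$ tends in probability to a constant in $(0,\rho^2)$. Then w.h.p.\ $L(D)\ge C_0(D)-n^{0.45}$.
\end{theorem}

\begin{theorem}\label{thm-front}
For every $c>1$ the functional $J$ has a minimizer $x^*$, unique up to shifts. The pair $\xi^*=(x^*,y^*)$ solves
\begin{equation}\label{eq-front}
x_k=e^{-cy_k}\phi(cx_{k-1}),\qquad y_k=e^{-cx_k}\phi(cy_{k+1}).
\end{equation}
The sequence $x^*$ decreases strictly from $\rho$ to $0$, and $y^*$ increases strictly from $0$ to $\rho$, with exponential convergence. The linearization of~\eqref{eq-front} at $\xi^*$ has no nonzero solution tending to $0$ at both ends. Moreover $0<f(c)<\rho^2$, and $f$ and $\sigma^2$ are real-analytic.
\end{theorem}

\begin{theorem}\label{thm-clt}
If $D\sim\cP(n,c)$ with $c>1$, then $(C_0(D)-f(c)n)/\sqrt n$ converges in distribution to $\mathcal N(0,\sigma^2(c))$, and $\sigma^2(c)>0$.
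\end{theorem}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-1}}]
Take $c'=-n\log(1-c/n)=c+O(1/n)$. Deleting loops and merging parallel arcs turns $\cP(n,c')$ into $\cD(n,c/n)$, and affects no path and no cycle other than a loop. One obtains $\cP(n,c')$ from $\cP(n,c)$ by adding $O(1)$ arcs in expectation, each of which changes $C_0$ by at most $2K$ (Lemma~\ref{lem-lp} below). So Theorem~\ref{thm-clt} holds for $\cP(n,c')$ as well. By~\eqref{eq-dual}, no cycle or path has more than $C_0+2K$ vertices. Theorems~\ref{thm-patch} and~\ref{thm-front} give the matching lower bound and the remaining assertions.
\end{proof}

We record some standard properties of the program; see~\cite{Topkis} for the lattice arguments. Adding a lower pin is the same as raising a duplicate of a lower wall, and adding an upper pin is the same as lowering a duplicate of an upper wall.

\begin{lemma}\label{lem-lp}
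Consider a pinned digraph.
\begin{enumerate}
\item[(i)] There are a least optimal potential $(a^-,b^-)$ and a greatest one $(a^+,b^+)$. They are integral, take values in $[-K,K]$, and do not decrease when a pin is raised. We put $X_v=b^-_v$ and $Y_v=a^+_v$.
\item[(ii)] Adding an upper pin $(u,j)$ increases $C$ by $(X_u-j)_+$. Adding a lower pin $(v,i)$ increases $C$ by $(i-Y_v)_+$. Adding an arc increases $C$ by at most $2K$.
\item[(iii)] If several pins are raised, the change in $C$ is at most the sum of the changes caused by raising each of them alone. The same holds for lowering.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $H(p\wedge q)+H(p\vee q)\le H(p)+H(q)$. If $p,q$ are potentials for two vectors of pin levels, then $p\wedge q$ and $p\vee q$ are potentials for their minimum and maximum. Hence $C$ is submodular in the levels, which gives (iii), and we also get the lattice and monotonicity statements in (i). The optimal potentials are described by difference constraints with integer constants, which gives integrality. A value $a_v>K$ or $b_v<-K$ could be improved by truncation.

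For (ii), the value with the new upper pin is convex in $j$, integral at integers, and equal to $C$ exactly for $j\ge X_u$. It is also $1$-Lipschitz, since lowering $b_u$ violates no constraint. Lower pins are symmetric, and a new arc $u\to v$ is accommodated by setting $b_u=-K$.
\end{proof}

Reversing all arcs and replacing $(a,b)$ by $(-b,-a)$ exchanges lower and upper pins. We call this \emph{reflection}.

\subsection{Long cycles from the relaxation}\label{sec:patch}
Let $N^+(S)$ be the set of heads of arcs with tail in $S$. Call $S$ \emph{almost out-closed} if $|S|\ge\log^2n$ and $|S\triangle N^+(S)|\le|S|/\log^2n$. Define $N^-(S)$ and \emph{almost in-closed} sets symmetrically.

\begin{lemma}\label{lem-closed}
Let $D\sim\cP(n,c')$ with $c'=c+o(1)$, and fix $\epsilon>0$. With probability $1-o(n^{-1})$, every almost out-closed or almost in-closed set has more than $(\rho-\epsilon)n$ vertices. W.h.p., every almost out-closed $S$ and almost in-closed $T$ satisfy $|S\cap T|\ge(\rho^2-\epsilon)n$.
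\end{lemma}
\begin{proof}
Let $|S|=s\le(\rho-\epsilon)n$. Each vertex lies in $N^+(S)$ independently with probability $q=\phi(c's/n)\ge(1+\gamma)s/n$, where $\gamma$ now depends on $\epsilon$ as well. There are $e^{o(s)}$ sets within distance $s/\log^2n$ of $S$, and each equals $N^+(S)$ with probability at most $e^{o(s)}q^s(1-q)^{n-s}$. The expected number of almost out-closed sets of size $s$ is therefore at most $e^{o(s)}\P(\mathrm{Bin}(n,q)=s)\le e^{-\gamma s}$. Summing over $s\ge\log^2n$ gives the first claim.

For fixed $r$, let $A^+$ and $A^-$ be the sets of vertices that end, respectively start, a directed walk of length $r$. By local convergence to the Poisson tree, w.h.p.\ $|A^\pm|=(\rho_r+o(1))n$ and $|A^+\cap A^-|=(\rho_r^2+o(1))n$, where $\rho_r\downarrow\rho$. Also, w.h.p.\ every set of $o(n)$ vertices has an $r$-neighborhood of size $o(n)$. Each vertex of $S\setminus A^+$ is within distance $r$ of $S\setminus N^+(S)$. So $|S\setminus A^+|=o(n)$, and likewise $|T\setminus A^-|=o(n)$. The first claim now gives $|S\cap T|\ge(\rho_r^2-2(\rho_r-\rho)-o(1))n$, and we take $r$ large.
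\end{proof}

For an integral potential put $W_k=\{v:b_v\le k\le a_v\}$, so that $H=\sum_k|W_k|$.

\begin{lemma}\label{lem-flux}
Suppose that a pinned digraph has no almost in-closed set of size at most $\rho n/2$, and has at most $r$ upper pins of level at most $-K/2$. If at most $\rho n/2$ vertices have $Y_v<-K/2$, then at most $K^2(r+1)$ vertices have $Y_v=-K$.
\end{lemma}
\begin{proof}
Use the greatest optimal potential, and let $T_k=\{v:a_v<k\}$. By maximality, $a_v\ge b_v-1$, and each $b_v$ equals the least of its upper bounds. So for $k\le-K/2$ the set $T_k\cup W_k=\{v:b_v\le k\}$ consists of $N^-(T_{k+1})$ and at most $r$ other vertices. Thus
\begin{equation}\label{eq-Tk}
|T_{k+1}\triangle N^-(T_{k+1})|\le|T_{k+1}\setminus T_k|+|W_k|+r .
\end{equation}
Raise all coordinates below $k$ to $k$, except for $b_v$ at the vertices carrying the $r$ low upper pins. The result is a potential, and comparing costs gives $\sum_{l<k}|W_l|\le|T_k|+Kr$.

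Suppose that $|T_{1-K}|>K^2(r+1)$. No $T_l$ with $-K<l\le-K/2$ is almost in-closed. Summing~\eqref{eq-Tk} therefore yields $\sum_{l\le k}|T_l|\le3|T_k|\log^2n$ for $k\le-K/2$. These partial sums then grow by a factor of at least $1+1/(3\log^2n)$ at each of $K/2-1$ steps. They eventually exceed $Kn$, which is impossible.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-patch}}]
We assume the conclusions of Lemma~\ref{lem-closed}. Let $\cF$ be a uniformly chosen optimal family in~\eqref{eq-dual}, and let $\nu=\nu(\cF)$.

\step{Step 1: $\nu\le K^2$.} Each path starts at a vertex with $Y_v=-K$ and ends at one with $X_v=K$. By Lemma~\ref{lem-flux} and its reflection, we are done unless both $\{Y_v<-K/2\}$ and $\{X_v>K/2\}$ have more than $\rho n/2$ vertices. In that case use~\eqref{eq-Tk}, which holds with $r=0$ for all $k<0$. Its right-hand sides sum to at most $2n$, so some set $\{Y_v<k\}$ with $k\le0$ is almost in-closed. By reflection, some set $\{X_v>l\}$ with $l\ge0$ is almost out-closed. These sets are disjoint because $X_v\le b_v^+\le Y_v+1$, contradicting Lemma~\ref{lem-closed}.

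\step{Step 2: residual randomness.} From now on $p=(a,b)$ is the least optimal potential, and $B_k=W_{k-1}\cap W_k=\{v:b_v<k\le a_v\}$. By convexity, whether $p$ is the least optimal potential depends only on the program in a neighborhood of $p$. This has two consequences.

First, arcs with $b_u<a_v$ play no role. Given $p$, the tight arcs and $\cF$, they are still independent Poisson variables. In particular, each $B_k$ spans a fresh Poisson digraph.

Second, fix $k$ and a permutation $\pi$ of $W_k$. Give each $v\in W_k$ the out-arcs and the $b$-value of $\pi(v)$. Near $p$, the terms of $H$ at $W_k$ are linear and their sum is unaffected. So we obtain an equally likely digraph, together with its least optimal potential, the same set $W_k$, and a bijection between optimal families. Hence the law of $(D,p,\cF)$ is invariant under this operation for a uniformly random $\pi$.

After the operation, as we follow $\cF$, the ways out of successive vertices of $W_k$ are sampled uniformly without replacement. In particular, the expected number of cycles of $\cF$ meeting $W_k$ is at most $1+\log n$. Along $\cF$ the potential rises by one at each vertex outside $\bigcup_kW_k$, so every cycle meets some $W_k$. Thus w.h.p.\ $\cF$ has $O^*(1)$ components.

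The way out of a vertex of $W_k$ determines whether that vertex is in $B_k$. It also determines whether the next vertex of $W_k$ along $\cF$ is in $B_{k+1}$, with at most $\nu$ exceptions. Chernoff's bound for sampling without replacement shows that w.h.p., for all $k$, all $B\in\{B_k,B_{k+1}\}$ and all subpaths $\Pi$ of $\cF$,
\begin{equation}\label{eq-equi}
|\Pi\cap B|=\mu+O^*(\sqrt\mu+1),\qquad\text{where }\mu=|\Pi\cap W_k|\,|B|/|W_k| .
\end{equation}

\step{Step 3: the sets $B_k$ are large.} Let $U_k^+$ and $U_k^-$ be the sets of vertices of $\cF$ with $b_v\ge k$ and with $a_v<k$, respectively. Let $S_k$ be the set of vertices reachable from $U_k^+$ inside $\{b_v\ge k\}$. Let $S'_k$ be the set of vertices that can reach $U_k^-$ inside $\{a_v<k\}$.

We have $N^+(S_k)\subset S_k\cup B_k$. A vertex of $S_k\setminus N^+(S_k)$ begins a maximal run of $U_k^+$ along $\cF$, and each such run either ends a path or is followed by a vertex of $B_k$. Therefore $|S_k\triangle N^+(S_k)|\le2|B_k|+\nu$, and symmetrically for $S'_k$. Moreover $S_k\cap S'_k\subset S_k\setminus N^+(S_k)$. By Lemma~\ref{lem-closed},
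\begin{equation}\label{eq-cut}
\min(|U_k^+|,|U_k^-|)\lesssim|B_k|+1 .
\end{equation}

We claim that $|B_{k^*}|\ge n/K^2$ for some $k^*$. Suppose not, and take the largest $k$ with $|U_k^+|\ge|V(\cF)|/2$. Then $U_k^+$ and $U_{k+1}^-$ both have linear size, so $S_k$ and $S'_{k+1}$ are almost closed. A vertex of $S_k\cap S'_{k+1}$ outside $\cF$ would have $b_v\le k\le a_v$, contrary to complementary slackness. So $C_0=|V(\cF)|-2K\nu\ge(\rho^2-o(1))n$, against our hypothesis.

\step{Step 4: $B_{k^*}$ is well spread.} We show that every subpath $\Pi$ of $\cF$ with $|\Pi|\ge n^{0.1}$ satisfies $|\Pi\cap B_{k^*}|\gtrsim|\Pi|$. Any $2K+2$ consecutive vertices of $\cF$ meet $\bigcup_kW_k$, so $|\Pi\cap W_k|\gtrsim|\Pi|$ for some $k$. Assume $k\ge k^*$; the other case is symmetric.

For $k^*\le i\le k$, the set $U_i^+$ contains the predecessors along $\cF$ of the vertices of $W_k$, and $U_i^-$ contains the successors of those of $B_{k^*}$. Hence $|B_i|\gtrsim|W_k|$ by~\eqref{eq-cut}. With $\alpha=|\Pi\cap W_k|/|W_k|$ we get $\alpha|B_i|\gtrsim|\Pi|$. Apply~\eqref{eq-equi} alternately to $B_i\subset W_i$ and to $B_i\subset W_{i-1}$. Each of the $O(K)$ applications has relative error $O(n^{-0.04})$. So $\Pi$ contains a fraction $(1+o(1))\alpha$ of each of $B_k,W_{k-1},B_{k-1},\dots,B_{k^*}$, as required.

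\step{Step 5: patching.} Open each cycle of $\cF$ into a path, and expose the fresh arcs inside $B_{k^*}$. The longest path has $\gtrsim n$ vertices. By Step 4, w.h.p.\ an arc from its last third to its first third closes a cycle. Its two leftover ends join the other paths.

Put $w=\lceil n^{0.4}\rceil$ and discard the paths with fewer than $2w$ vertices. Divide the middle third of the long path into $\gtrsim n^{0.6}$ blocks, each consisting of two consecutive windows of $w$ vertices. Say that a block \emph{accepts} a path $\Pi$ if there is an arc from its first window to the first $w$ vertices of $\Pi$, and an arc from the last $w$ vertices of $\Pi$ to its second window. By Step 4 this has probability $\gtrsim(w^2/n)^2\ge n^{-0.4}$, independently over the blocks.

Thus w.h.p.\ each of the $O^*(1)$ paths is accepted by at least $n^{0.1}$ blocks. We insert the paths into the cycle at distinct blocks, losing at most $4w$ vertices each time. The final cycle has at least $|V(\cF)|-O^*(n^{0.4})\ge C_0-n^{0.45}$ vertices.
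\end{proof}

\subsection{Uniqueness of the front}\label{sec:front}
\begin{lemma}\label{lem-exist}
Minimizers of $J$ exist. For each minimizer $x$, the sequence $y_k=\frac1c\log(\phi(cx_{k-1})/x_k)$ gives a solution of~\eqref{eq-front} with the monotonicity and limits stated in Theorem~\ref{thm-front}. Moreover,
\begin{equation}\label{eq-action}
f=\sum_k\big(\phi(cx_{k-1})\phi(cy_k)-cx_ky_k\big)\in(0,\rho^2),
\end{equation}
and the reflected sequence $(y_{1-k})_k$ is also a minimizer.
\end{lemma}
\begin{proof}
The function $\Psi$ is nondecreasing in $p$ and nonincreasing in $x$. So capping the entries at $\rho$ does not increase $J$, and deleting an entry with $x_k\ge x_{k-1}$ decreases $J$ by at least its $k$th term. The tails may be made constant at an arbitrarily small cost. Hence there is a minimizing sequence of nonincreasing $x$ with values in $[0,\rho]$, and we shift each so that $x_0\ge\rho/2>x_1$. A pointwise limit has $J\le f$ by Fatou's lemma. Its limits at $\pm\infty$ lie in $\{0,\rho\}$ because $J$ is finite, so it is a minimizer.

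Let $x$ be any minimizer. Its entries are positive, since $\partial_x\Psi(p,0^+)=-\infty$ for $p>0$. With $y_k=\frac1c\log_+(\phi(cx_{k-1})/x_k)$, the condition $\partial J/\partial x_k=0$ is the second equation of~\eqref{eq-front}. So the $y_k$ are all zero or all positive. The former would give $x_k\ge\phi(cx_{k-1})$ for all $k$, which is incompatible with $x_k\to0$. Thus all terms of $J$ are positive, and $x$ is strictly decreasing by the deletion argument.

Clearly $y_k\to0$ as $k\to-\infty$. As $k\to\infty$ we have $\liminf cy_k\ge\log c$. The upper and lower limits of $y_k$ are therefore positive fixed points of $y\mapsto\phi(cy)$, and so equal $\rho$. Convergence is exponential because $ce^{-c\rho}<1$.

The sum in~\eqref{eq-action} equals $J(x)$ term by term. This sum and~\eqref{eq-front} are invariant under $(x_k,y_k)\mapsto(y_{1-k},x_{1-k})$. So the reflected sequence is a minimizer, and $y$ is strictly increasing. Finally, the sequence with $x_k=\rho$ for $k\le0$ and $x_k=(1-\rho)\phi(cx_{k-1})$ for $k\ge1$ has $J=\rho^2+\rho\sum_{k\ge1}(\phi(cx_k)-cx_k)<\rho^2$.
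\end{proof}

We now pass to complex solutions. Put $\omega=c\rho$, $s=cx$ and $t=cy$. An \emph{orbit} is a complex solution of
\begin{equation}\label{eq-orbit}
s_k=ce^{-t_k}\phi(s_{k-1}),\qquad t_k=ce^{-s_k}\phi(t_{k+1})
\end{equation}
with all imaginary parts in $(-\pi,\pi)$, which tends to $(\omega,0)$ at $-\infty$ and to $(0,\omega)$ at $+\infty$. It is an \emph{upper orbit} if $\Im s_k<0<\Im t_k$ for all $k$.

For $|\Im w|<\pi$ and $w\notin(-\infty,0]$, let
\[
m(w)=\frac{\Im w}{\arg w},\qquad g(w)=\frac{\arg\phi(w)}{\arg w},
\]
extended continuously to $w>0$ by $m(w)=w$ and $g(w)=w/(e^w-1)$. The formula $\phi(w)/w=\int_0^1e^{-uw}\,du$ shows that $0<g<1<m+g$. Also $\Re w\le m(w)$, and $(m,g)\to(0,1)$ as $w\to0$.

Taking arguments in~\eqref{eq-orbit}, we see that for an upper orbit the numbers $\alpha_k=-\arg s_k$ and $\beta_k=\arg t_k$ are a positive solution of
\begin{equation}\label{eq-lin}
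\alpha_k=m(t_k)\beta_k+g(s_{k-1})\alpha_{k-1},\qquad\beta_k=m(s_k)\alpha_k+g(t_{k+1})\beta_{k+1}.
\end{equation}
For a positive real orbit, \eqref{eq-lin} is the linearization of~\eqref{eq-orbit} in the variables $-\log s_k$ and $\log t_k$. In both cases
\begin{equation}\label{eq-lyap}
(\alpha_k-\beta_k)-(\alpha_{k-1}-\beta_{k-1})=(m+g-1)(t_k)\,\beta_k+(m+g-1)(s_{k-1})\,\alpha_{k-1},
\end{equation}
and the ratio $h_k=\alpha_k/\beta_k$ obeys
\begin{equation}\label{eq-ricc}
h_k=m(t_k)+g(s_{k-1})g(t_k)\frac{h_{k-1}}{1-m(s_{k-1})h_{k-1}} .
\end{equation}
A solution remains positive as long as $m(s_k)h_k<1$. Hence a solution that starts with a smaller nonnegative ratio than a positive solution stays positive and keeps the smaller ratio.

\step{The shooting function.} With the principal logarithm, \eqref{eq-orbit} defines a holomorphic and locally invertible map $(s_k,t_k)\mapsto(s_{k+1},t_{k+1})$. Its fixed points $(\omega,0)$ and $(0,\omega)$ are saddles with eigenvalues $g(\omega)^{\pm1}$. By the holomorphic stable manifold theorem, the local unstable manifold of the first is a graph $s=\Upsilon(t)$. By symmetry, the local stable manifold of the second is $t=\Upsilon(s)$.

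The function $\Upsilon$ is holomorphic in $(c,t)$ and real for real arguments, and linearizing gives $\Upsilon'(0)<0$. The induced maps on the two manifolds are real with positive derivative. So near the saddles, the condition $\Im s<0<\Im t$ cuts out a half-disc in each manifold, and this half-disc is preserved as we move towards the saddle.

Given an orbit, take $k_0$ large. Start from $(s_{-k_0},t_{-k_0})=(\Upsilon(z),z)$, iterate, and let $F_c(z)=t_{k_0}-\Upsilon(s_{k_0})$. The orbits uniformly close to the given one correspond to the nearby zeros of $F_c$. For a positive real orbit, differentiating in $z$ gives a solution of~\eqref{eq-lin} that is positive for $k\le-k_0$. We call the orbit \emph{stable} if this solution is positive for all $k$.

Stability is equivalent to positivity for $k\le k_0$ together with $F_c'\ge0$. Indeed, at time $k_0$ we have $\partial_z(s,t)=(\partial_zs)\,(1,\Upsilon')+F_c'\cdot(0,1)$. The first summand generates a positive solution along which $\partial_z(s,t)\to0$. The vector $(0,1)$ generates a solution that stays positive by~\eqref{eq-ricc}, and along which $\partial_zt\to\infty$.

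\step{Minimizers are stable.} Suppose that $\alpha_l,\beta_l>0$ for all $l\le k$. Vary $(x_l)_{l\le k}$ along the unstable manifold, using $x_k$ as the parameter. The terms of $J$ up to the $k$th have total derivative $-t_k$, and hence second derivative $ct_k/(s_kh_k)$. For $l>k$ keep $t_l$ fixed and set $x_l=e^{-t_l}\phi(cx_{l-1})$. The remaining terms of $J$ then add up to
\[
\phi(cx_k)\phi(t_{k+1})+\sum_{l>k}\big(\phi(cx_l)\phi(t_{l+1})-x_lt_l\big).
\]
The first term here has second derivative $-ct_k$, and each summand has a nondegenerate maximum at the original $x_l$. Minimality forces $s_kh_k<1$, so $\alpha_{k+1},\beta_{k+1}>0$.

\smallskip
Let $\cZ_c$ be the set of all upper orbits and all stable orbits. Each comes with a positive solution of~\eqref{eq-lin}, for which $\alpha_k-\beta_k$ is increasing by~\eqref{eq-lyap}. By~\eqref{eq-ricc}, $\liminf_{k\to\infty}h_k\ge\omega/(1-g(\omega))>1$, and symmetrically $\limsup_{k\to-\infty}h_k<1$. So a shift makes the orbit \emph{centered}, meaning that $h_k\le1$ for $k\le0$ and $h_k\ge1$ for $k\ge1$. Then~\eqref{eq-lin} gives
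\begin{equation}\label{eq-half}
\Re t_k\le1\quad(k\le0),\qquad \Re s_k\le1\quad(k\ge1).
\end{equation}

\begin{lemma}\label{lem-compact}
Consider a sequence of centered orbits in $\cZ_c$, along which $c\to c_\infty\in(1,\infty]$. For all but finitely many of them the following hold.
\begin{enumerate}
\item[(i)] The numbers $|s_k|$ for $k\le0$, and $|t_k|$ for $k\ge1$, are uniformly bounded away from $0$. If $c_\infty=\infty$ they are at least $c/6$.
\item[(ii)] The real parts of all entries are uniformly bounded below.
\end{enumerate}
Moreover, if $c_\infty<\infty$, then a subsequence converges uniformly in $k$ to an element of $\cZ_{c_\infty}$.
\end{lemma}
\begin{proof}
Arguments about a positive solution of~\eqref{eq-lin} are symmetric under $(s_k,t_k)\mapsto(\overline{t_{1-k}},\overline{s_{1-k}})$, and we use this freely.

\step{Part (i).} If $|w|\ge2$ and $|\Im w|<\pi$ then $|\phi(w)|\ge1/2$. For large $c$, induction from $-\infty$ using~\eqref{eq-half} therefore gives $|s_k|\ge c/(2e)$ for $k\le0$.

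Let $c_\infty<\infty$, and suppose that $s_k\to0$ along a subsequence, where $k\le0$ minimizes $|s_k|$. By~\eqref{eq-orbit} and~\eqref{eq-half}, $s_{k-j}\to0$ for each fixed $j$. Since $|s_k|\le|s_{k-1}|$, we have $\liminf\Re t_k\ge\log c_\infty>0$. In the limit, $t_{k-j}$ is the $j$th iterate of $t_k$ under $c\phi$. This map preserves the right half-plane and has the attracting fixed point $\omega$, so by Schwarz's lemma its iterates tend to $\omega$. Thus the orbits spend arbitrarily long stretches arbitrarily close to $(0,\omega)$ before time $0$. Then~\eqref{eq-ricc} gives $h>1$ there, a contradiction.

\step{Part (ii).} Let $-R$ be the least real part of an entry, say $\Re s_j=-R$, and suppose that $R\to\infty$. All values of $\phi$ along the orbit have modulus at most $2e^R$. From $R\le|s_j|\le2ce^{R-\Re t_j}$ we get $|t_j|\le R+\log c+O(1)$. Hence $|\phi(t_{j+1})|=|t_j|e^{-R}/c\to0$, so $t_{j+1}\to0$ and $|s_{j+1}|\sim ce^R$. By the choice of $R$ we must have $\Re s_{j+1}\sim ce^R$. So $j+1\le0$ by~\eqref{eq-half}, and $|t_{j+1}|\le2ce^R\exp(-ce^R/2)$.

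While $t$ is small, a backward step multiplies $|t|$ by at most $2ce^R$. Therefore $|t_i|\le\exp(-ce^R/4)$ for $j-R\le i\le j$. Now $s_{i-1}=-\log(1-s_ie^{t_i}/c)$, and the map $w\mapsto-\log(1-w/c)$ is a $1/c$-contraction of the left half-plane that fixes $0$. It follows that $s_{j-\lfloor R\rfloor}\to0$, contradicting (i).

\step{Uniform convergence of the tails.} Let $c_\infty<\infty$. By (ii) and~\eqref{eq-orbit}, the orbits are uniformly bounded. For $w$ in a bounded part of the strip,
\[
(m+g-1)(w)\,|\arg w|=\Big|\arg\int_0^1e^{uw}\,du\Big|\ge\gamma|\Im w| .
\]
Summing~\eqref{eq-lyap} therefore gives $\sum_k(|\Im s_k|+|\Im t_k|)\le M$.

Let $\Gamma$ be the set of pointwise limits of our orbits seen from times tending to $-\infty$. This set is compact and shift-invariant, and its elements have $|s_k|\ge\gamma$. We claim that it contains only the constant solution $(\omega,0)$.

First take a real element of $\Gamma$. The signs of $s_k$ and $t_k$ do not depend on $k$, and~\eqref{eq-orbit} gives
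\begin{equation}\label{eq-prod}
s_kt_k\,g(s_{k-1})=s_{k-1}t_{k-1}\,g(t_k),
\end{equation}
where $g(w)=w/(e^w-1)$ for all real $w$. There are four cases.
\begin{itemize}
\item If $s<0$, then $t\le0$, because $\alpha_k\le\beta_k$ along the approximating orbits. So $|s_k|\ge c|s_{k-1}|$, contradicting boundedness.
\item If $s>0>t$, then $|s_kt_k|$ grows geometrically by~\eqref{eq-prod}, again contradicting boundedness.
\item If $s,t>0$, the ratios $h_k\le1$ pass to the limit and give a positive solution $(\alpha,\beta)$ of~\eqref{eq-lin}. Starting from ratio $0$ at time $0$ gives a second solution, with $0\le\alpha'_k\le\beta'_k$ for $k\ge0$. For both, \eqref{eq-lyap} and $s_k\ge\gamma$ show that the first coordinate tends to $0$ and the second stays bounded as $k\to\infty$. But $s_kt_k(\alpha_k\beta'_k-\alpha'_k\beta_k)$ is a nonzero constant, by~\eqref{eq-lin} and~\eqref{eq-prod}. This is a contradiction.
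\item If $s>0=t$, then $s\equiv\omega$, since no other real backward orbit of $c\phi$ stays in a compact subset of $(0,\infty)$.
\end{itemize}
The imaginary parts of any element of $\Gamma$ are summable, so by the real case it tends to $(\omega,0)$ in both directions. Near that point $|t|$ expands, so $t\equiv0$. Since $\omega$ is attracting for $c\phi$, also $s\equiv\omega$. This proves the claim. Together with its symmetric counterpart, it shows that a subsequence converges uniformly in $k$.

\step{The limit is in $\cZ_{c_\infty}$.} No entry of the limit vanishes, since otherwise $s\equiv0$ or $t\equiv0$. The identities $|\arg s_k|=\Im t_k+|\arg\phi(s_{k-1})|$ and their symmetric versions pass to the limit.

If $s_k<0$ for some $k$, they force $s_l<0$ and $t_l$ real for all $l>k$. Solving~\eqref{eq-orbit} backwards then gives $s_l<0$ for all $l$, which is impossible. Hence all arguments and all imaginary parts have modulus less than $\pi$. The same identities show that if one entry is real, then all entries are real and positive.

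So the limit is an upper orbit or a positive real one. In the latter case, its derivative in $z$ is a limit of derivatives of stable orbits, or of vectors $\Im(s_k,t_k)/\Im z$ of upper orbits. The corresponding solution of~\eqref{eq-lin} is thus nonnegative and nonzero, and therefore positive.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-front}}]
We first show that no shooting function of an orbit in $\cZ_c$ vanishes identically. By Lemma~\ref{lem-compact}, the orbits for which it does form a compact set modulo shifts. If this set is nonempty, it contains upper orbits. The function $\lim_{k\to-\infty}\arg t_k$ is continuous and shift-invariant, being the argument of the linearizing (Koenigs) coordinate on the unstable manifold. So it attains its maximum over this set at an upper orbit. But all nearby $z$ also give upper orbits in the set, contradicting the open mapping theorem.

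Thus $\cZ_c$ is finite modulo shifts. Give an upper orbit a weight equal to the order $r$ of the corresponding zero of $F_c$. Give a stable orbit the weight $r/2$ if $r$ is even, and $(r\pm1)/2$ if $r$ is odd, where the sign is that of the leading coefficient. In all cases the weight is the number of solutions of $F_c(z)=i\epsilon$ near this zero with $\Im z>0$, for small $\epsilon>0$. The weight is at least $1$, because stable orbits have $F_c'\ge0$.

The total weight of $\cZ_c$ modulo shifts is locally constant in $c$. To see this, take a small disc around each of the finitely many zeros. By Lemma~\ref{lem-compact}, these discs account for all of $\cZ_{c'}$ when $c'$ is close to $c$. In a disc around a nonreal zero, every zero of $F_{c'}$ gives an upper orbit, and their total order is constant. In a disc around a real zero, the elements of $\cZ_{c'}$ are the zeros with $\Im z>0$ and the real zeros with $F_{c'}'\ge0$. Their total weight is the number of solutions of $F_{c'}(z)=i\epsilon$ in the upper half-disc. Since $F_{c'}$ is real on the real axis, no solution crosses the boundary, and this number is constant.

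Now let $c$ be large. By Lemma~\ref{lem-compact}, a centered orbit has $\Re s_k\ge c/7$ and $|t_k|\le u$ for $k\le0$, where $u=O(ce^{-c/7})$, and symmetrically for $k\ge1$. Compare two such orbits. Let $d_1$ be the largest difference between their small coordinates, and $d_2$ the largest difference between their large ones. By~\eqref{eq-orbit},
\[
d_1=O(u(d_1+d_2)),\qquad d_2=O(ud_2+cd_1).
\]
Hence $d_1=d_2=0$. The same estimates apply to bounded solutions of the linearized equations, so the zero of $F_c$ is simple. The total weight is therefore $1$ for large $c$, and hence for all $c>1$. Since minimizers are stable, there is only one up to shifts.

For nondegeneracy, let $x^z$ follow the unstable manifold up to time $k_0$, and then follow the stable manifold from the point with the same $s_{k_0}$. Then $\partial J/\partial x_k=0$ for $k\ne k_0$, so
\[
\frac{d}{dz}J(x^z)=F_c(z)\,\Big|\frac{dx^z_{k_0}}{dz}\Big| .
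\]
At the minimizer, $r$ is therefore odd and the leading coefficient is positive. The weight $(r+1)/2$ equals $1$, so $r=1$. Thus the two manifolds meet transversally, which is the assertion about the linearization.

By the implicit function theorem, this zero continues holomorphically in $c$. For real $c$ it remains stable, and so remains the minimizer. The series~\eqref{eq-sigma} and~\eqref{eq-action} converge locally uniformly for complex $c$, so $f$ and $\sigma^2$ are analytic.
\end{proof}

\subsection{Controlling the fluctuations of the relaxation}\label{sec:clt}
Let $\Lambda=\{1-K,\dots,K\}$. A \emph{profile} is a pair $\zeta=(x,y)$ of vectors in $[0,1]^\Lambda$, with $x$ nonincreasing and $y$ nondecreasing. Quantities of size $e^{-\gamma K}$ will be called \emph{negligible}.

To account for the walls, we modify the front. Define $\bar\xi=(\bar x,\bar y)$ by
\[
\bar x_k=e^{-cy^*_k}\phi(c\bar x_{k-1}),\qquad\bar y_k=e^{-cx^*_k}\phi(c\bar y_{k+1})\qquad(k\in\Lambda),
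\]
reading $\phi(c\bar x_{-K})$ and $\phi(c\bar y_{K+1})$ as $1$. The numbers $ce^{-cx^*_{k-1}-cy^*_k}$ are at most $g(cx^*_{k-1})<1$ and tend to $g(\omega)$ at both ends. Induction then shows that $\bar\xi$ is a profile with
\[
0\le\bar x_k-x_k^*\le e^{-\gamma(K+k-1)},\qquad 0\le\bar y_k-y^*_k\le e^{-\gamma(K-k)} .
\]

Let $\eta\in[0,1]$ and $\tau=1-\eta$. Given $\zeta$, put
\[
s=c(\tau x+\eta\bar x),\qquad t=c(\tau y+\eta\bar y),\qquad P_k=\phi(s_{k-1}),\qquad Q_k=\phi(t_k),
\]
with $P_{1-K}=Q_{K+1}=1$. Define the action $\cA_\eta$ and the residual $r_\eta=(r^x,r^y)$ by
\[
\cA_\eta(\zeta)=\sum_{k=1-K}^{K+1}P_kQ_k-\tau c\sum_{k\in\Lambda}x_ky_k,\qquad r^x_k=x_k-e^{-t_k}P_k,\qquad r^y_k=y_k-e^{-s_k}Q_{k+1}.
\]
Then $\nabla_x\cA_\eta=-\tau c\,r^y$ and $\nabla_y\cA_\eta=-\tau c\,r^x$. Up to negligible errors, $r_\eta(\bar\xi)=0$ and $\cA_\eta(\bar\xi)=f+\eta c\sum\bar x_k\bar y_k$. Finally, set
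\[
d=\|\zeta-\bar\xi\|_2,\qquad R=c\sum_{k\in\Lambda}(x_k-\bar x_k)(y_k-\bar y_k),\qquad\cE=\cA_\eta(\zeta)-\cA_\eta(\bar\xi)+K^2\|r_\eta\|_2^2+\frac1n .
\]

\begin{lemma}\label{lem-quad}
Every profile satisfies $\eta d^2\le M\cE$ and $\sqrt\eta\,R\le M\cE$ for all $\eta\in(0,1]$.
\end{lemma}
\begin{proof}
We omit negligible errors, which the term $1/n$ absorbs. Write $\bar t,\bar P,\bar Q$ for the values at $\bar\xi$, and $\Delta_\eta=\cA_\eta(\zeta)-\cA_\eta(\bar\xi)$.

\step{Step 1.} For any $x\in[0,1]^\Lambda$ let
\[
J_\eta(x)=\sup_{t\ge0}\Big(\sum_kP_k\phi(t_k)-\sum_{k\in\Lambda}x_k(t_k-\eta\bar t_k)\Big),
\]
where $\phi(t_{K+1})=1$. Extending $x$ by $\rho$ on the left and by $0$ on the right, we have $J_0(x)\ge J(x)\ge f$. We claim that
\begin{equation}\label{eq-strict}
J_\eta(x)\ge\cA_\eta(\bar\xi)+\gamma\eta\tau\sum_{k\ge0}(x_k-\bar x_k)^2 .
\end{equation}
Since $\partial_p\partial_x\Psi\le0$, we have $J_\eta(x)+J_\eta(\bar x)\ge J_\eta(x\vee\bar x)+J_\eta(x\wedge\bar x)$. Also $J_\eta(\bar x)=\cA_\eta(\bar\xi)$. So we may assume that $x\ge\bar x$ or $x\le\bar x$.

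If $x\ge\bar x$, restrict the supremum defining $J_0$ to $t\le\bar t$. From left to right, raise each $x_k$ to $e^{-\bar t_k}\phi(cx_{k-1})$ if it is smaller. During this move the $k$th term has slope $-\bar t_k$, and the next has slope at most $ce^{-c\bar x_k}\bar Q_{k+1}=\bar t_k$. So the restricted supremum does not increase, and at the end the restriction is inactive. It was therefore at least $f$ to begin with. If $x\le\bar x$, restrict to $t\ge\bar t$ and lower the coordinates instead.

In either case, writing $P'_k=\phi(cx_{k-1})$, we find $t'$ such that $Q'_k=\phi(t'_k)$ satisfies
\[
\sum P'_kQ'_k-\sum x_kt'_k\ge f,\qquad(P'_k-\bar P_k)(\bar Q_k-Q'_k)\ge0 .
\]
Take $t=\tau t'+\eta\bar t$ in the definition of $J_\eta(x)$. Strong concavity of $\phi$ on $[0,c]$ gives
\[
P_k\phi(t_k)\ge\tau P'_kQ'_k+\eta\bar P_k\bar Q_k+\eta\tau(P'_k-\bar P_k)(\bar Q_k-Q'_k)+\gamma\eta\tau(x_{k-1}-\bar x_{k-1})^2\min(Q'_k,\bar Q_k).
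\]
The last two terms add up to at least $\gamma\eta\tau(x_{k-1}-\bar x_{k-1})^2\bar Q_k$, and $\bar Q_k\ge\gamma$ for $k\ge1$. Since $\cA_\eta(\bar\xi)=\tau f+\eta\sum\bar P_k\bar Q_k$, summing over $k$ proves~\eqref{eq-strict}.

\step{Step 2.} There are constants $\gamma_0>0$ and $\vartheta<1$ such that every profile with $\|r_\eta\|_\infty\le\gamma_0$ satisfies
\begin{equation}\label{eq-contr}
\tau c\,e^{-s_{k-1}-t_k}\le\vartheta\qquad\text{for all }k .
\end{equation}
First, $\max(s_{k-1},t_k)\ge\gamma_1$ for some constant $\gamma_1>0$. When $\eta$ is bounded below, this follows from $s\ge\eta c\bar x$ and $t\ge\eta c\bar y$. When $\tau c\ge(1+c)/2$ and $t_k\le\gamma_1$, we have $s_j\ge\tau c(e^{-\gamma_1}P_j-\gamma_0)$ for all $j\le k$. For $\gamma_0\ll\gamma_1\ll1$ this keeps $s_j\ge\gamma_1$, by induction from the wall.

If $s_{k-1}\ge\gamma_1$, monotonicity gives $\tau ce^{-t_k}\phi(s_{k-1})\le s_{k-1}+c\gamma_0$. Dividing by $e^{s_{k-1}}-1$ gives~\eqref{eq-contr}. The case $t_k\ge\gamma_1$ is symmetric.

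\step{Step 3.} If $\|r_\eta\|_\infty\le\gamma_0$, with $\gamma_0$ small enough, then
\begin{equation}\label{eq-S1}
\gamma\eta d^2\le\Delta_\eta+M\|r_\eta\|_2^2 .
\end{equation}
Keeping $y$ fixed, solve the equations $r^x=0$ from left to right, and call the solution $x'$. By~\eqref{eq-contr} this recursion is contracting near $x$, so $\|x'-x\|_2\le M\|r_\eta\|_2$. Since $\cA_\eta$ is concave in each of $x$ and $y$,
\begin{equation}\label{eq-xprime}
J_\eta(x')=\cA_\eta(x',y)\le\cA_\eta(x,y)+M\|r_\eta\|_2^2 .
\end{equation}
By~\eqref{eq-strict}, the right side of~\eqref{eq-S1} is thus at least $\gamma\eta\tau\sum_{k\ge0}(x_k-\bar x_k)^2$. By reflection it is also at least $\gamma\eta\tau\sum_{k\le0}(y_k-\bar y_k)^2$.

The bound~\eqref{eq-contr} holds at $\zeta$ and at $\bar\xi$, and hence on the segment between them. So
\[
|x_k-\bar x_k|\le\vartheta|x_{k-1}-\bar x_{k-1}|+c|y_k-\bar y_k|+|r^x_k| .
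\]
This inequality and its reflection control the remaining coordinates, and~\eqref{eq-S1} follows when $\tau\ge1/(4c)$. For smaller $\tau$, the map $\zeta\mapsto\zeta-r_\eta(\zeta)$ is a $\frac12$-contraction. Then $d\le2\|r_\eta\|_2$, and it suffices to increase $M$.

\step{Step 4.} If $\|r_\eta\|_\infty>\gamma_0/2$ the lemma is trivial, because $|\Delta_\eta|$, $d^2$ and $|R|$ are $O(K)$. Otherwise~\eqref{eq-S1} gives the first assertion, and also the second when $\eta$ is bounded below.

For small $\eta$, apply~\eqref{eq-S1} to the same profile at $\eta'=\eta+\sqrt\eta$. On $[\eta,\eta']$ the residual moves by $O(\sqrt\eta)$ in $\ell^\infty$ and by $O(\sqrt\eta\,d)$ in $\ell^2$. Direct differentiation gives
\[
\partial_\eta\Delta_\eta=-R+c\sum_k\big((x_k-\bar x_k)r^y_k+(y_k-\bar y_k)r^x_k\big).
\]
Hence $0\le\Delta_{\eta'}+M\|r_{\eta'}\|_2^2\le\Delta_\eta-\sqrt\eta\,R+M(\|r_\eta\|_2^2+\eta d^2)$. Together with the first assertion, this gives the second.
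\end{proof}

When $\eta$ is very small we will need the following substitute.

\begin{lemma}\label{lem-near}
If a profile has $\|r_0\|_1\le n^{-0.1}$ and $\cA_0\le f+n^{-0.1}$, then for some $j\in\Z$,
\[
|x_k-x^*_{k-j}|+|y_k-y^*_{k-j}|\le n^{-\gamma}\qquad\text{for all }|k|\le K/2 .
\]
\end{lemma}
\begin{proof}
Take $x'$ as in~\eqref{eq-xprime}. Then $f\le J(x')\le J_0(x')\le f+2n^{-0.1}$, and
\[
J_0(x')-J(x')=\Psi(1,x'_{1-K})-\Psi(\rho,x'_{1-K})\ge\gamma y_{1-K}^2 .
\]
Since $y_{k+1}\le M(y_k+|r^y_k|)$, there is $\gamma_2>0$ such that $y_k\le n^{-\gamma}$ for $k\le-K+\gamma_2\log n$. The equation for $x$ then gives $x_k\ge\rho-n^{-\gamma}$ in this range, and $x_k\le\rho+n^{-\gamma}$ from the end of this range onwards. The reflected statements hold at the other wall.

Cap both coordinates at $\rho$, and extend the profile by $(\rho,0)$ on the left and $(0,\rho)$ on the right. The resulting monotone pair $(\tilde x,\tilde y)$ satisfies~\eqref{eq-front} with total error at most $n^{-\gamma}$. By H\"older continuity of $\Psi$, it also has $J(\tilde x)\le f+o(1)$.

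Shift it so that $\tilde x_0\ge\rho/2>\tilde x_1$. As in Lemma~\ref{lem-exist}, any pointwise limit as $n\to\infty$ is a minimizer, hence a shift of $\xi^*$. The convergence holds in $\ell^1$. Indeed, for $k\ge k_0$ with $k_0$ large, monotonicity and the equations give, up to the errors,
\[
\tilde x_k\le\vartheta\tilde x_{k-1},\qquad\rho-\tilde y_k\le\vartheta(\rho-\tilde y_{k+1})+c\tilde x_k ,
\]
and the left tail is symmetric.

By the inverse function theorem, it remains to show that the linearization of~\eqref{eq-front} is invertible on $\ell^1\oplus\ell^1$. With $\vartheta_k=ce^{-cx^*_{k-1}-cy^*_k}\le\vartheta$, it is the operator
\[
(u,v)\mapsto\big(u_k-\vartheta_ku_{k-1}+cx^*_kv_k,\ \ v_k-\vartheta_{k+1}v_{k+1}+cy^*_ku_k\big)_k .
\]
Replacing $\vartheta_1$, the $x_k^*$ with $k\ge1$, and the $y^*_k$ with $k\le0$ by zero is a compact perturbation. It makes the operator block triangular and invertible. So the linearization is Fredholm of index zero, and it is injective by Theorem~\ref{thm-front}.
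\end{proof}

\step{The interpolation.} Fix a small $\epsilon\in(0,0.01)$, and let
\[
\ell=n^{1/2-2\epsilon},\qquad\eta_0=n^{-1/2-\epsilon},\qquad\eta_1=n^{-1/2+5\epsilon}.
\]
For $\eta\in[\eta_0,1]$, let $G$ be the pinned digraph built from the walls and the following independent ingredients.
\begin{itemize}
\item The arcs are those of $\cP(n,\tau c)$.
\item Each vertex has Poisson$(\eta c)$ lower pins, with independent levels $i$ satisfying $\P(i\ge k)=\bar x_k$. It also has Poisson$(\eta c)$ upper pins, with independent levels $j$ satisfying $\P(j<k)=\bar y_k$.
\item There are $m_1$ \emph{extra} lower pins of level $K$ and $m_2$ extra upper pins of level $-K$, at independent uniform vertices. Here $m_1$ and $m_2$ are independent, with law $w_m\propto(m+1)(m+2)(1-1/\ell)^m$ on $m\ge0$.
\end{itemize}
The profile $\hat\xi$ of $G$ is given by $\hat x_k=\frac1n\#\{v:X_v\ge k\}$ and $\hat y_k=\frac1n\#\{v:Y_v<k\}$. From now on $d$, $R$ and $\cE$ are evaluated at $\hat\xi$. Put
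\[
\sD=(\E d^2)^{1/2},\qquad\delta=\frac{\sD}\ell+\frac\ell n .
\]

\begin{lemma}\label{lem-cavity}
The following hold uniformly in $\eta$.
\begin{enumerate}
\item[(i)] Let $u,v$ be independent uniform vertices. Except with probability $O^*(\delta)$, no pin added at $u$ changes $X_v$ or $Y_v$, and adding the arc $u\to v$ increases $C$ by $(X_u-Y_v)_+$.
\item[(ii)] $\E\|r_\eta(\hat\xi)\|_2^2\lesssim\delta$ and $\E C/n=\E\cA_\eta(\hat\xi)+O^*(\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Xi(G)=\sum_k\big((\hat x_k-\bar x_k)-(\hat y_k-\bar y_k)\big)$. This differs from $\frac1n\sum_v(X_v+Y_v)$ by a constant, and $|\Xi|\lesssim d$. Let $G^+$ and $G^-$ be obtained from $G$ by adding $K$ further extra lower pins, respectively upper pins. Put $\kappa=\E[\Xi(G^+)-\Xi(G^-)]$.

We have $|w_{m-K}/w_m-1|\lesssim1/\ell+1/(m+1)$ and $\sum_mw_m(m+1)^{-2}=O(\ell^{-2})$. By Cauchy--Schwarz,
\[
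\E[\Xi(G^+)-\Xi(G)]=\sum_m(w_{m-K}-w_m)\,\E[\Xi\mid m_1=m]\lesssim\sD/\ell .
\]
The same bound holds for $G^-$, so $\kappa\lesssim\sD/\ell$.

Add pins of arbitrary levels at up to $K$ uniform vertices. By Lemma~\ref{lem-lp}(i), all resulting values of $X$ and $Y$ lie between those of $G^-$ and $G^+$. So the expected $\ell^1$ change of the profile is at most $\kappa$, even if the levels are chosen adaptively. Likewise, the probability that some choice of levels changes $(X_v,Y_v)$ at a further uniform vertex is at most $\kappa$. The constraint of an arc $u\to v$ amounts to an upper pin $(u,k)$ and a lower pin $(v,k)$, for the best $k$. Now (i) follows from Lemma~\ref{lem-lp}(ii).

For (ii), consider the vertex $v=n$. Up to an event of probability $O(\ell/n)$, we may suppose that $v$ has no loop, that its degree is at most $K$, and that the extra pins are placed on $[n-1]$. Let $G'=G-v$, let $\hat\xi'$ be its profile (still normalized by $n$), and define $\kappa'$ for $G'$ as above.

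Fixing $(a_v,b_v)=(a,b)$ amounts to adding upper pins of level $a$ at the in-neighbors of $v$ and lower pins of level $b$ at its out-neighbors. Hence $\E\|\hat\xi-\hat\xi'\|_1\lesssim\kappa'+\ell/n$. The bound above, applied to $G'$, reads $\kappa'\lesssim(\sD^2+\kappa'+\ell/n)^{1/2}/\ell$. It follows that $\kappa'\lesssim\delta$.

Except with probability $O^*(\delta)$, the pins at the neighbors of $v$ do not affect each other's values of $X$ and $Y$. In that case, with $X$ and $Y$ computed in $G'$, the least cost given $(a,b)$ is
\[
C(G')+(1+a-b)_++\sum_{u\to v}(X_u-a)_++\sum_{v\to u}(b-Y_u)_+ ,
\]
subject to the pins at $v$. Let $A$ be the largest of the lower pin levels at $v$ and the values $X_u$ of its in-neighbors. Let $B$ be the smallest of the upper pin levels at $v$ and the values $Y_u$ of its out-neighbors. Define $A'$ like $A$, but omitting one in-neighbor with the largest $X_u$. Minimizing, we find that in $G$,
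\[
X_v=\min(A+1,B),\qquad Y_v=\max(A,B-1),\qquad(1+a^-_v-b^-_v)_+=(1+A'-B)_+ .
\]
Given $G'$, the pair $(A,A')$ is independent of $B$. With $s,t,P,Q$ evaluated at $\hat\xi'$, we have $\P(A<k)=e^{-s_k}$, $\P(A'<k)=(1+\tau c\hat x'_k)e^{-s_k}$ and $\P(B\ge k)=e^{-t_k}$. Therefore
\begin{gather*}
\P\big(\min(A+1,B)\ge k\big)=e^{-t_k}P_k,\qquad\P\big(\max(A,B-1)<k\big)=e^{-s_k}Q_{k+1},\\
\E(1+A'-B)_+=\sum_kP_kQ_k-\tau c\sum_k\hat x'_ke^{-s_k}Q_{k+1}=\cA_\eta(\hat\xi')+\tau c\sum_k\hat x'_kr^y_k(\hat\xi').
\end{gather*}

Let $\psi$ be a function of the profile whose supremum and Lipschitz constant are $O^*(1)$. By symmetry of the vertices, $\E[\psi(\hat\xi)\hat x_k]=\E[\psi(\hat\xi)\mathbf 1\{X_v\ge k\}]$. Replacing $\hat\xi$ by $\hat\xi'$ and back gives $\E[\psi\,r^x_k]=O^*(\delta)$, and similarly $\E[\psi\,r^y_k]=O^*(\delta)$. Taking $\psi=r^x_k$ and $\psi=r^y_k$ gives the first claim of (ii). The second follows from $\E C/n=\E(1+a_v^--b_v^-)_+$ and the choice $\psi=\hat x_k$.
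\end{proof}

We will use two standard consequences of the Mecke formula~\cite{LP}. Let $\Pi$ be a Poisson process with finite intensity measure $\mu$, and let $\nabla_z$ denote the effect of adding the point $z$. First, if the intensity varies in a direction $\mu'$, the derivative of $\E F(\Pi)$ is $\int\E\nabla_zF\,d\mu'$. Second, for bounded $h$,
\begin{equation}\label{eq-mecke}
\E\Big(\sum_{z\in\Pi}h(z,\Pi-z)-\int h(z,\Pi)\,d\mu\Big)^2=\E\int h^2\,d\mu+\E\iint\nabla_{z'}h(z,\Pi)\,\nabla_zh(z',\Pi)\,d\mu\,d\mu .
\end{equation}

Let $\Delta_0$, $\Delta_1$ and $\Delta_2$ be the increments of $C$ on adding, respectively, a random arc, a random lower pin and a random upper pin, where the pins have the laws of the Poisson pins. By Lemmas~\ref{lem-lp}(ii) and~\ref{lem-cavity}(i),
\begin{equation}\label{eq-incr}
\E[\Delta_1\mid G]=\sum_k\bar x_k\hat y_k,\qquad\E[\Delta_2\mid G]=\sum_k\hat x_k\bar y_k,\qquad\E\Big|\E[\Delta_0\mid G]-\sum_k\hat x_k\hat y_k\Big|\lesssim\delta .
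\end{equation}

\begin{lemma}\label{lem-rem}
If $\epsilon$ is small enough, then $\sD\lesssim(\eta\ell)^{-1/2}$ and $\int_{\eta_0}^1\E|R|\,d\eta=o(n^{-1/2})$.
\end{lemma}
\begin{proof}
Let $\Phi(\eta)=\E C/n-\cA_\eta(\bar\xi)$. At $\eta=1$ there are no arcs, and $\Phi(1)=O^*(\ell/n)$. By~\eqref{eq-incr} and Lemma~\ref{lem-cavity}(ii),
\[
-\Phi'=\E R+O^*(\delta),\qquad\E\cE=\Phi+O^*(\delta).
\]
Lemma~\ref{lem-quad} gives $-\Phi'\le M\eta^{-1/2}\Phi+O^*(\eta^{-1/2}\delta)$. Since $\eta^{-1/2}$ is integrable, Gr\"onwall's inequality yields
\[
\eta\sD^2\le M\,\E\cE\lesssim\delta(\eta)+\int_\eta^1u^{-1/2}\delta(u)\,du .
\]
The trivial bound $\delta\lesssim1/\ell$ now gives $\E\cE\lesssim1/\ell$ and $\sD\lesssim(\eta\ell)^{-1/2}$. Substituting this back, the integral is $\lesssim\ell^{-3/2}+\ell/n\lesssim\ell/n$. Therefore $\sD^2\lesssim\ell/(n\eta)+(\eta\ell)^{-2}$. As $|R|\le cd^2$,
\[
\sqrt n\int_{\eta_1}^1\E|R|\,d\eta\lesssim\frac\ell{\sqrt n}+\frac{\sqrt n}{\eta_1\ell^2}\le2n^{-\epsilon}.
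\]

It remains to show that $\E|R|\lesssim n^{-\gamma}$ for $\eta_0\le\eta\le\eta_1$, with $\gamma$ independent of $\epsilon$; we then choose $\epsilon<\gamma/5$. In this range $\cA_\eta$ and $r_\eta$ are within $O^*(\eta)$ of $\cA_0$ and $r_0$. Apply Markov's inequality to $\cE\ge0$ and to $\|r_\eta\|_2^2$. With probability $1-O(n^{-0.1})$, Lemma~\ref{lem-near} applies to $\hat\xi$ and produces a shift $j$. If $j=0$ then $|R|\lesssim n^{-\gamma}$, the levels $|k|>K/2$ being handled by monotonicity. By reflection, it suffices to show that $j>0$ has probability $O(n^{-0.1})$.

Raise every pin by one, including the walls. By translation invariance, $C$ does not change. We show that for $j>0$ the bound of Lemma~\ref{lem-lp}(iii) is nevertheless negative, outside an event of probability $O(n^{-0.1})$.

The upper walls contribute at most $0$, and the extra pins $O^*(\ell)$. The lower walls contribute $\#\{v:Y_v=-K\}$. When $j>0$ we have $\hat y_{-K/2}=o(1)$, and there are only $O^*(\ell)$ upper pins of level at most $-K/2$. So this contribution is $O^*(\ell)$, by Lemmas~\ref{lem-closed} and~\ref{lem-flux}.

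Now consider the Poisson pins, with $X$ and $Y$ computed without the pin in question. A lower pin $(v,k-1)$ contributes $\mathbf 1\{Y_v<k\}$, and an upper pin $(u,k-1)$ contributes $-\mathbf 1\{X_u\ge k\}$. By~\eqref{eq-mecke} and Lemma~\ref{lem-cavity}(i), the sum of these contributions differs from the corresponding integral by $O^*(\eta n/\sqrt\ell)$ in $L^2$. By Chebyshev's inequality and Lemma~\ref{lem-near}, the sum is therefore at most
\[
\eta cn\Big(\sum_k(x^*_{k-1}-x^*_k)y^*_{k-j}-\sum_k(y^*_k-y^*_{k-1})x^*_{k-j}+o(1)\Big).
\]
The difference of the two series decreases with $j$. For $j=1$, summation by parts shows that it equals $-\sum_k(x^*_{k-1}-x^*_k)(y^*_k-y^*_{k-1})<0$. Since $\eta n\ge n^\epsilon\ell$, the total is negative, as claimed.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-clt}}]
Let $N$ be the number of arcs of $G$. Fix real $\theta$ and $\lambda$, and put
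\[
V=\frac{C-n\cA_\eta(\bar\xi)-\lambda(N-\tau cn)}{\sqrt n},\qquad\chi(\eta)=\E e^{i\theta V}.
\]
The parameter $\lambda$ serves only to show that $\sigma^2>0$. Differentiating,
\[
\chi'=cn\,\E\Big[e^{i\theta V}\Big(e^{i\theta\Delta_1/\sqrt n}+e^{i\theta\Delta_2/\sqrt n}-e^{i\theta(\Delta_0-\lambda)/\sqrt n}-1\Big)\Big]-i\theta c\sqrt n\Big(\sum_k\bar x_k\bar y_k+\lambda\Big)\chi .
\]
We expand the exponentials to second order, recalling that the increments are at most $2K$. By~\eqref{eq-incr}, the first-order terms combine to $-i\theta\sqrt n\,\E[e^{i\theta V}R]+O^*(\sqrt n\,\delta)$.

Let $\Gamma_1=\sum_kx^*_ky^*_k$ and $\Gamma_2=\sum_{k,l}x^*_{k\vee l}y^*_{k\wedge l}$. We have $\E[\Delta_1^2\mid G]=\sum_{k,l}\bar x_{k\vee l}\hat y_{k\wedge l}$, with analogous formulas for the other increments. So the conditional first and second moments of all three increments are $\Gamma_1$ and $\Gamma_2$, up to errors of mean $O^*(\sD+\delta)$. Hence
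\[
\chi'=-\frac{\theta^2c}2\big(\Gamma_2+2\lambda\Gamma_1-\lambda^2\big)\chi+O^*\big(\sqrt n\,\E|R|+\sqrt n\,\delta+\sD+n^{-1/2}\big).
\]
By Lemma~\ref{lem-rem}, the error integrates to $o(1)$ over $[\eta_0,1]$.

At $\eta=1$, removing the extra pins changes $C$ by $O^*(\ell)$ in expectation. What remains is a sum of $n$ independent copies of $(1+A-B)_+$, where $A$ is the highest lower pin at a vertex and $B$ the lowest upper pin. This variable is at most $2K+1$ and has mean $\cA_1(\bar\xi)$. Its variance tends to $\sum_{k,l}P^*_{k\vee l}Q^*_{k\wedge l}-(\sum_kP^*_kQ^*_k)^2=\sigma^2+c\Gamma_2$. By Lindeberg's theorem and the differential equation,
\[
\chi(\eta_0)\longrightarrow\exp\Big(-\frac{\theta^2}2\big(\sigma^2-2c\lambda\Gamma_1+c\lambda^2\big)\Big).
\]
Since $|\chi|\le1$, the choice $\lambda=\Gamma_1$ gives $\sigma^2\ge c\Gamma_1^2>0$.

Finally take $\lambda=0$. At $\eta_0$, the pinned digraph $G$ can be coupled with $D\sim\cP(n,c)$ and its walls so that they differ in $O(\eta_0n+\ell)$ arcs and pins in expectation. Each of these changes the value by at most $2K$, so $\E|C-C_0(D)|=o(\sqrt n)$. Also $n\cA_{\eta_0}(\bar\xi)=fn+o(\sqrt n)$, and the theorem follows.
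\end{proof}

\section{Concluding remarks}\label{sec:concl}
We have shown that for every $c>1$ the longest cycle of $\cD(n,c/n)$ has length $f(c)n$ up to Gaussian fluctuations of order $\sqrt n$. For large $c$, the function $f$ necessarily coincides with the limit found in~\cite{AF2}, and the theorem of~\cite{KLS} describes its leading behavior, $1-f(c)\sim2e^{-c}$. Analyticity means that neither $f$ nor $\sigma^2$ has a phase transition beyond $c=1$.

The front can be described by a single recursion. By uniqueness, its reflection is one of its shifts. The parity of this shift is constant in $c$, and can be read off for large $c$. After a shift we therefore have $y^*_k=x^*_{1-k}$, and so $x^*_k=e^{-cx^*_{1-k}}(1-e^{-cx^*_{k-1}})$.

Our estimates are not uniform as $c\downarrow1$, and we have not treated $c=1+o(1)$. It is natural to expect asymptotic normality whenever $c$ is bounded and $(c-1)^3n\to\infty$. We have also made no attempt to optimize the error in Theorem~\ref{thm-patch}. Finding the true order of $C_0-L$ would be a first step towards a local limit theorem.

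\end{document}
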